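\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\de}{\partial}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Monge-Amp\`ere equations with H\"older densities]{Schauder and $C^{1,1}$ estimates for complex Monge-Amp\`ere equations with H\"older densities on almost Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Calabi-Yau theorem in H\"older spaces on every compact almost Hermitian manifold: a positive $C^{\alpha}$ density gives a unique $C^{2,\alpha}$ solution of the complex Monge-Amp\`ere equation. This follows from a bound for the full real Hessian which also allows the density to vanish. In particular, Chu's $C^{1,1}$ estimate for degenerate equations survives multiplication of the density by an arbitrary positive H\"older function. The proof never differentiates the equation. It applies the maximum principle to averages of the solution over small ellipsoids.
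\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,\omega,J)$ is a closed connected almost Hermitian manifold of real dimension $2n$, with Riemannian metric $g$ and Levi-Civita connection $\nabla$. Writing $\ddbar\vp=\frac12(dJd\vp)^{(1,1)}$, we study the equation
\begin{equation}\label{CMA}
(\omega+\ddbar\vp)^{n}=f\omega^{n},\qquad \omega+\ddbar\vp>0,\qquad \sup_{M}\vp=0.
\end{equation}
For smooth positive $f$ it is solvable, once $f$ is multiplied by a suitable constant. This is due to Yau \cite{Yau} for K\"ahler metrics, to Tosatti-Weinkove \cite{TW} for Hermitian metrics, and to Chu-Tosatti-Weinkove \cite{CTW} in general. The hypothesis on $f$ has since been weakened in two directions.

In the first direction $f$ may approach zero. Chu \cite{Chu} bounded the real Hessian $\nabla^{2}\vp$ in terms of a $C^{1}$ bound for $f^{1/n}$ and a lower bound for $\nabla^{2}(f^{1/n})$, extending a result of B{\l}ocki \cite{Blocki}. Like that of \cite{CTW}, his proof differentiates the equation twice.

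In the second direction $f$ stays positive but is only H\"older continuous, and one asks for a $C^{2,\alpha}$ estimate like Caffarelli's \cite{Caf} for the real equation. Such an estimate holds once $\Delta\vp$ is bounded \cite{DZZ,Wang,TWWY,Chu16}, so the problem is to bound second derivatives of $\vp$ without using any derivative of $f$. For integrable $J$ this was achieved very recently. See Li-Wang-Zheng \cite{LWZ} for K\"ahler manifolds, \cite{Herm} for Hermitian manifolds, Huang-Zhang \cite{HZ} for the Dirichlet problem, and \cite{DHH,Pog} for interior estimates. To our knowledge the problem has remained open for non-integrable $J$.

We prove one estimate that covers both directions. Given $\alpha\in(0,1)$ and $\Lambda>0$, consider the following condition on $G=f^{1/n}$:
\begin{equation}\label{H}
G(\exp_{x}w)+G(\exp_{x}(-w))-2G(x)\geq-\Lambda\big(|w|^{2}+G(x)|w|^{\alpha}\big)
\end{equation}
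for all $x\in M$ and all $w\in T_{x}M$ with $|w|\leq1$.

\begin{theorem}\label{Main}
Let $\vp$ be a smooth solution of \eqref{CMA}, and suppose that $f^{1/n}$ satisfies \eqref{H}. Then
\[
\sup_{M}|\vp|+\sup_{M}|\nabla\vp|+\sup_{M}|\nabla^{2}\vp|\leq C,
\]
where $C$ depends only on $(M,\omega,J)$, $\alpha$, $\Lambda$ and $\sup_{M}f$.
\end{theorem}

The term $|w|^{2}$ in \eqref{H} accounts for a lower bound on $\nabla^{2}(f^{1/n})$, so Theorem \ref{Main} contains \cite[Theorem 1.1]{Chu}. The term $G(x)|w|^{\alpha}$ accounts for a $C^{\alpha}$ bound on $\log f$, and this gives the Schauder theory of \eqref{CMA}.

\begin{theorem}\label{Schauder}
Let $\alpha\in(0,1)$ and let $f\in C^{\alpha}(M)$ be positive. There is a unique pair $(\vp,b)\in C^{2}(M)\times\mathbb{R}$ such that
\[
(\omega+\ddbar\vp)^{n}=e^{b}f\omega^{n},\qquad \omega+\ddbar\vp>0,\qquad\sup_{M}\vp=0 .
\]
Moreover $\vp\in C^{2,\alpha}(M)$, and $\|\vp\|_{C^{2,\alpha}}+|b|\leq C$, where $C$ depends only on $(M,\omega,J)$, $\alpha$ and $\|\log f\|_{C^{\alpha}}$.
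\end{theorem}

The two terms can also be used together. Call a function $F$ \emph{semiconvex} if, in local coordinates, it is the sum of a convex function and a smooth function.

\begin{theorem}\label{Degenerate}
Let $f=e^{\psi}F^{n}$, where $\psi\in C^{\alpha}(M)$ for some $\alpha\in(0,1)$, and $F\geq0$ is semiconvex and not identically zero. Then there are $b\in\mathbb{R}$ and $\vp\in C^{1,1}(M)\cap C^{2,\alpha}_{\rm loc}(\{f>0\})$ such that, almost everywhere,
\[
(\omega+\ddbar\vp)^{n}=e^{b}f\omega^{n},\qquad \omega+\ddbar\vp\geq0 .
\]
In particular this holds for $f=e^{\psi}|s|^{N}$, where $N\geq n$ and $s\not\equiv0$ is a $C^{2}$ section of a Hermitian vector bundle.
\end{theorem}

The corresponding results in \cite{Chu} require $\psi\in C^{2}$. As far as we know, Theorem \ref{Degenerate} is new even on K\"ahler manifolds. H\"older continuity of $\psi$ cannot be replaced by continuity, already for $n=1$, where the equation is Poisson's.

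As an application we obtain pluricomplex Green's functions for rough volume forms. For smooth $\psi$ see Phong-Sturm \cite{PS} and \cite[Theorem 1.4]{Chu}.

\begin{corollary}\label{Green}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n\geq2$ and let $\psi\in C^{\alpha}(M)$. Let $z$ be holomorphic coordinates centered at $p\in M$, and let $\chi$ be a cutoff function supported in the chart and equal to $1$ near $p$. For all small $\ve>0$ there are $b\in\mathbb{R}$ and $\vp\in\mathrm{PSH}(M,\omega)\cap C^{2,\alpha}_{\rm loc}(M\setminus\{p\})$ such that
\[
(\omega+\ddbar\vp)^{n}=e^{\psi+b}\omega^{n}+(2\pi\ve)^{n}\delta_{p},
\]
and $\vp-\ve\chi\log|z|^{2}$ lifts to a $C^{1,1}$ function on the blow-up of $M$ at $p$.
\end{corollary}

We do not treat Dini continuous densities or boundary value problems, and we do not lower the exponent $1/n$ of \cite{Chu}.

\medskip

Let us describe the proof of Theorem \ref{Main}. When $J$ is not integrable, a translate of a $J$-complex line is no longer complex, and the resulting errors involve the whole real Hessian. Averages of $\vp$ over balls do not control these errors. We therefore average over all nearly round ellipsoids. Let $W$ be the amount by which such an average exceeds the value at the center, and let $r$ be the size of the ellipsoid. We maximize a weighted version of $W/r^{2}$ over center, shape and size. The weight increases with $r$ like a small power, which forces the maximum to occur at a positive scale.

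At the maximum we move the ellipsoid so that each of its points traces an almost $J$-holomorphic disc. This can be done while dilating the ellipsoid at any prescribed rate, and we choose the rate so as to cancel the gradient term in the maximum principle. The resulting inequality is an almost equality in the arithmetic-geometric mean inequality. It follows that the even part of $\Delta\vp$ is almost constant on the ellipsoid. A linear lemma then shows that $W/r^{2}$ decreases too slowly in $r$ to balance the weight, which is a contradiction. No third derivatives are estimated, and no separate gradient estimate is needed.

Several ingredients have antecedents. Averaging through an exponential map, with a radius that varies with the point, comes from Demailly's regularization \cite{Dem94} and Kiselman's minimum principle \cite{Kis}. Moving nearby points together is in the spirit of Ishii-Lions \cite{IL} and of Krylov's quasiderivatives \cite{Kry}. The barrier $e^{-A\vp}$ is used as in \cite{CTW,Chu}, and the use of a Liouville theorem after rescaling follows \cite{DK}. In $\mathbb{C}^{n}$, estimates that avoid differentiating the equation appear in \cite{DHH,Pog}.

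\section{Basic results and notation}

Put $d=2n$, and let $\ti g$ be the metric associated with $\omega+\ddbar\vp$. Since $Jd\vp=-d\vp\circ J$, for every real tangent vector $X$ we have
\begin{equation}\label{gtilde}
\ti g(X,X)=|X|^{2}+\tfrac12\big(\nabla^{2}\vp(X,X)+\nabla^{2}\vp(JX,JX)\big)+d\vp(T(X)),
\end{equation}
where $T(X)=\frac12\big((\nabla_{JX}J)X-(\nabla_{X}J)JX\big)$. We will only use that $T$ is a smooth $TM$-valued quadratic form with $T(JX)=T(X)$. We regard $\ti g$ as a Hermitian form on $(TM,J)$, and $\tr\ti g$, $\det\ti g$ denote the sum and the product of its $n$ eigenvalues relative to $g$. Thus \eqref{CMA} says $\det\ti g=f$, and there is a smooth vector field $V$ with
\begin{equation}\label{trace}
\tr\ti g=n+\tfrac12\Delta\vp+d\vp(V).
\end{equation}

We quote two results.

\begin{proposition}[{\cite[Theorem 1.1, Propositions 2.3 and 3.1]{CTW}}]\label{known}
\leavevmode
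\begin{enumerate}
\item For smooth $f>0$ there is $b\in\mathbb{R}$ such that \eqref{CMA}, with $e^{b}f$ in place of $f$, has a smooth solution.
\item Every smooth solution of \eqref{CMA} satisfies $\int_{M}|\vp|\,\omega^{n}\leq C(M,\omega,J)$ and $\sup_{M}|\vp|\leq C(M,\omega,J,\sup_{M}f)$.
\end{enumerate}
\end{proposition}

\begin{proposition}[\cite{TWWY,Chu16}]\label{EK}
Let $\Omega'\Subset\Omega\subset M$ be open and let $\vp$ be a smooth solution of \eqref{CMA}. If $\|\vp\|_{C^{2}(\Omega)}+\|\log f\|_{C^{\alpha}(\Omega)}\leq L$, then $\|\vp\|_{C^{2,\alpha}(\Omega')}\leq C(M,\omega,J,\Omega,\Omega',\alpha,L)$.
\end{proposition}

This is proved in \cite{TWWY} with a smaller exponent on the left, and in \cite{Chu16} with the exponent $\alpha$. Both proofs are local.

The next two lemmas are elementary.

\begin{lemma}\label{AMGM}
For a positive definite Hermitian $n\times n$ matrix $H$, in the operator norm,
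\[
\|H-(\det H)^{1/n}I\|^{2}\leq4\tr H\,\big(\tr H-n(\det H)^{1/n}\big).
\]
\end{lemma}

\begin{proof}
Let $\nu_{1}\geq\dots\geq\nu_{n}$ be the eigenvalues. Replacing $\nu_{1}$ and $\nu_{n}$ by their geometric mean preserves the determinant, so $\tr H-n(\det H)^{1/n}\geq(\sqrt{\nu_{1}}-\sqrt{\nu_{n}})^{2}$. The left side of the asserted inequality is at most $(\nu_{1}-\nu_{n})^{2}\leq4\nu_{1}(\sqrt{\nu_{1}}-\sqrt{\nu_{n}})^{2}$.
\end{proof}

Let $B$ be the unit ball of $\mathbb{R}^{d}$, with variable $v$. For a function $U$ on $B$, we write $\av{U}$ for its average and $U^{\rm ev}(v)=\frac12(U(v)+U(-v))$ for its even part. Green's formula gives
\begin{equation}\label{mean}
\av{U}-U(0)=\frac{1}{2d+4}\int_{B}k\,\Delta U,\qquad k(v)=\frac{2d+4}{d\,|B|}\int_{|v|}^{1}(\tau^{1-d}-\tau)\,d\tau .
\end{equation}
The kernel $k$ is radial, nonnegative and decreasing, and it vanishes on $\de B$. Taking $U=|v|^{2}$ shows that $\int_{B}k=1$.

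\begin{lemma}\label{linear}
Let $0<\mu\leq\frac12$. Let $\mathcal{L}=\sum a_{pq}\de_{p}\de_{q}$, where $(a_{pq})$ is a constant symmetric matrix with eigenvalues in $[(1+\mu)^{-1},(1-\mu)^{-1}]$. Suppose that $U\in C^{\infty}(\overline{B})$ and that $u=c_{1}-\frac{\Delta U}{2d+4}$ is nonnegative for some constant $c_{1}$. Then, for every constant $c_{2}$,
\[
\int_{B}(v\cdot\nabla u)\,k\leq4d\mu\int_{B}uk+C(d)\,\|(\mathcal{L}U)^{\rm ev}-c_{2}\|_{L^{d}(B)}.
\]
\end{lemma}

\begin{proof}
Regard $k$ as a function of $s=|v|$. Put $\zeta(v)=\int_{|v|}^{1}sk(s)\,ds$ and $j=-sk'(s)\geq0$. Then
\[
\nabla\zeta=-kv,\qquad D^{2}\zeta=j\,\frac{v\otimes v}{|v|^{2}}-kI .
\]
Both $\zeta$ and $\nabla\zeta$ vanish on $\de B$. Near the origin $|D^{2}\zeta|$ is $O(|v|^{2-d})$, or $O(|\log|v||)$ if $d=2$. So $\zeta\in W_{0}^{2,d/(d-1)}(B)$, which justifies the integrations by parts below.

We have $\Delta\zeta=j-dk$ and $\mathcal{L}\zeta\geq\frac{j}{1+\mu}-\frac{dk}{1-\mu}$. Hence
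\[
\Delta\zeta\leq(1+\mu)\mathcal{L}\zeta+4d\mu k .
\]
Since $u\geq0$, it follows that
\[
\int_{B}(v\cdot\nabla u)k=\int_{B}u\,\Delta\zeta\leq4d\mu\int_{B}uk+(1+\mu)\int_{B}u\,\mathcal{L}\zeta .
\]
Finally, $\mathcal{L}$ commutes with $\Delta$, and $\Delta\zeta$ is even with integral zero. Therefore
\[
\int_{B}u\,\mathcal{L}\zeta=-\frac{1}{2d+4}\int_{B}\mathcal{L}U\,\Delta\zeta=-\frac{1}{2d+4}\int_{B}\big((\mathcal{L}U)^{\rm ev}-c_{2}\big)\Delta\zeta,
\]
and H\"older's inequality finishes the proof.
\end{proof}

\section{Second order estimate}

We prove the estimate for an arbitrary tensor $T$ in \eqref{gtilde}. It therefore also applies, on closed manifolds, to the Monge-Ampère type equations of \cite[Section 6]{Chu}.

\begin{proposition}\label{second}
Let $T$ be a smooth $TM$-valued quadratic form with $T(JX)=T(X)$. Let $\vp\in C^{\infty}(M)$ satisfy $-\Lambda\leq\vp\leq0$. Suppose that the form $\ti g$ defined by \eqref{gtilde} is positive, and that $G=(\det\ti g)^{1/n}$ satisfies \eqref{H}. Then $\sup_{M}|\nabla^{2}\vp|$ is bounded by a constant depending only on $(M,g,J,T)$, $\alpha$ and $\Lambda$.
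\end{proposition}

Suppose that this is false. Then there is a sequence of such functions for which
\[
K:=\sup_{M}|\nabla^{2}\vp|\longrightarrow\infty .
\]
We omit the index, and every assertion below is made for $K$ sufficiently large. A constant $A\geq1$ will be fixed in Lemma \ref{mainineq}. The letter $C$ denotes constants depending only on $(M,g,J,T)$ and $\alpha$. The letter $C'$ denotes constants that may also depend on $\Lambda$ and $A$. The implied constants in $O(\cdot)$ are of type $C$. How large $K$ must be is allowed to depend on $\Lambda$ and $A$.

\subsection{Auxiliary function}

Taylor's formula along geodesics of length $K^{-1/2}$, together with \eqref{trace}, gives
\begin{equation}\label{grad}
|\nabla\vp|\leq C'\sqrt K,\qquad\Delta\vp\geq-C'\sqrt K .
\end{equation}
We also have
\begin{equation}\label{osc}
\sup_{x\in M}\ \operatorname*{osc}_{B_{g}(x,\,2K^{-1/2})}\vp\longrightarrow0 .
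\end{equation}
Indeed, take normal coordinates at any sequence of points and consider the functions $w\mapsto\vp(K^{-1/2}w)$. They are uniformly bounded, and they are bounded in $C^{2}$ on compact subsets of $\mathbb{C}^{n}$. By \eqref{gtilde} and \eqref{grad}, their standard complex Hessians are bounded below by $-o(1)$ on compact sets. So any subsequential limit is a bounded plurisubharmonic function on $\mathbb{C}^{n}$, and hence is constant.

Fix
\[
a=\frac{\alpha}{8n},\qquad\mu=\frac{a}{16d}.
\]
Choose a smooth function $0\leq\theta_{0}\leq1$ on symmetric $d\times d$ matrices, with $\theta_{0}(S)=1$ for $\|S-I\|\leq\mu/2$ and $\theta_{0}(S)=0$ for $\|S-I\|\geq\mu$. For $x\in M$ and a nonzero real linear map $P:\mathbb{R}^{d}\to T_{x}M$, define
\[
r=\Big(\frac{\tr P^{*}P}{d}\Big)^{1/2},\qquad\theta=\theta_{0}(r^{-2}P^{*}P),\qquad t=r\sqrt K,
\]
\[
W(x,P)=\av{\vp(\exp_{x}Pv)}-\vp(x).
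\]
The quantities $r$ and $\theta$ do not change when $P$ is followed by a linear isometry, and $\theta$ does not change when $P$ is rescaled. With $h(\vp)=e^{-A\vp}\geq1$, we consider
\[
Q(x,P)=\theta\,(1+t^{a})\,e^{h(\vp(x))}\,\frac{W(x,P)}{r^{2}},\qquad0<t\leq1 .
\]

Write $P=rP_{1}$. By Taylor's formula, $Q$ extends continuously to $r=0$, with value
\begin{equation}\label{zero}
\frac{\theta(P_{1})\,e^{h(\vp(x))}}{2d+4}\,\tr\big(P_{1}^{*}\,\nabla^{2}\vp(x)\,P_{1}\big).
\end{equation}
So $Q$ attains a maximum $Q_{\max}$ on the compact set of triples $(x,P_{1},r)$ with $0\leq t\leq1$. Let $Q_{0}\geq0$ be the maximum of \eqref{zero}.

\begin{lemma}\label{maxpoint}
The maximum $Q_{\max}$ is attained at a point $(x_{0},P)$ with $r>0$. At this point $t\to0$ as $K\to\infty$, and
\[
\theta\geq\frac1C,\qquad\frac{t^{2}}{C'}\leq W\leq Ct^{2},\qquad\sup_{B_{g}(x_{0},2r)}|\nabla^{2}\vp|\leq C\frac{W}{r^{2}} .
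\]
\end{lemma}

\begin{proof}
Given a unit vector $X\in T_{x}M$, choose $P_{1}$ with $P_{1}P_{1}^{*}$ proportional to $I+\frac{\mu}{2}X\otimes X$. Then $\theta(P_{1})=1$, so \eqref{zero} gives
\[
\Delta\vp+\tfrac{\mu}{2}\nabla^{2}\vp(X,X)\leq CQ_{0}e^{-h(\vp)} .
\]
The lower bound for $\Delta\vp$ in \eqref{grad} now bounds the eigenvalues of $\nabla^{2}\vp$, first from above and then from below:
\[
|\nabla^{2}\vp|\leq CQ_{0}e^{-h(\vp)}+C'\sqrt K .
\]
Taking the supremum gives $Q_{0}\geq K/C$. Then $Q_{0}e^{-h(\vp)}\geq K/C'$, so the last term can be absorbed, and
\begin{equation}\label{hessQ}
|\nabla^{2}\vp|\leq CQ_{0}e^{-h(\vp)}\quad\text{on }M .
\end{equation}

For a fixed smooth $\vp$, the ratio $W/r^{2}$ differs from its limit at $r=0$ by at most a multiple of $r$. Since $a<1$, the factor $1+t^{a}$ gives $Q_{\max}>Q_{0}$. So a maximum point has $r>0$, $\theta>0$ and $W>0$. In particular $\|r^{-2}P^{*}P-I\|<\mu$, and $|Pv|\leq2r$ on $B$.

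By \eqref{osc}, the oscillation of $h(\vp)$ on $B_{g}(x_{0},2r)$ tends to zero. Hence \eqref{hessQ} gives, on this ball,
\[
|\nabla^{2}\vp|\leq CQ_{\max}e^{-h(\vp(x_{0}))}\leq C\theta\,\frac{W}{r^{2}} .
\]
Taylor's formula gives $W\leq Cr^{2}\sup_{B_{g}(x_{0},2r)}|\nabla^{2}\vp|$. It follows that $\theta\geq1/C$ and $W\leq Ct^{2}$. From $Q_{\max}\geq K/C$ we get $W\geq t^{2}/C'$. Finally $W\to0$ by \eqref{osc}, so $t\to0$.
\end{proof}

From now on $P,r,t,W$ refer to this maximum point. Note that $r\leq t$, and that the point is interior because $0<t<1$.

\subsection{The maximum principle inequality}

Identify $T_{x_{0}}M$ unitarily with $\mathbb{C}^{n}$, so that $J(x_{0})$ is multiplication by $i=\sqrt{-1}$, and use normal coordinates centered at $x_{0}$. Let $D$ denote coordinate derivatives. Choose a smooth family of complex linear isometries $e(x):\mathbb{C}^{n}\to T_{x}M$ with $e(0)=I$, whose derivatives are bounded independently of $x_{0}$. In coordinates,
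\[
\exp_{x}(e(x)w)=x+e(x)w+R(x,w),
\]
where $R$ is smooth, vanishes to second order along $w=0$, and satisfies $R(0,w)=0$. At a point $y$, formula \eqref{gtilde} reads
\begin{equation}\label{coord}
\begin{split}
\ti g_{y}(X,X)={}&|X|_{y}^{2}+\tfrac12\big(D^{2}\vp(X,X)+D^{2}\vp(JX,JX)\big)\\
&+D\vp\cdot\beta_{y}(X,X),
\end{split}
\end{equation}
where $\beta_{y}$ is a vector-valued symmetric bilinear form depending smoothly on $y$. Since $W/r^{2}\geq K/C'$, Lemma \ref{maxpoint} and \eqref{grad} give
\begin{equation}\label{local}
r^{2}|D^{2}\vp|\leq CW,\qquad r^{2}|D\vp|\leq C'K^{-1/2}W\qquad\text{on }\{|y|\leq2r\}.
\end{equation}

\begin{lemma}\label{mainineq}
There is a choice of $A$, depending only on $(M,g,J,T)$ and $\alpha$, with the following property. For every unit vector $\xi\in\mathbb{C}^{n}$ there are vectors $Y(v)\in T_{Pv}M$, depending smoothly on $v\in\overline{B}$, such that $|Y-\xi|\leq C't$ and
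\[
\av{\ti g_{Pv}(Y,Y)}+W\leq(1+C'W)\,\ti g_{0}(\xi,\xi).
\]
\end{lemma}

\begin{proof}
Put $\lambda=\ti g_{0}(\xi,\xi)$ and $p^{2}=(D\vp(0)\cdot\xi)^{2}+(D\vp(0)\cdot i\xi)^{2}$. For small $z=z_{1}+iz_{2}\in\mathbb{C}$ set
\[
x(z)=z\xi+\tfrac12|z|^{2}\beta_{0}(\xi,\xi),\qquad P(z)=\big(I+z\eta+z_{2}B_{1}+\tfrac12|z|^{2}B_{2}\big)P .
\]
The complex number $\eta$ and the real linear endomorphisms $B_{1},B_{2}$ of $\mathbb{C}^{n}$ will be chosen in the order $B_{1},\eta,B_{2}$. We restrict $Q$ to the family $(x(z),e(x(z))P(z))$. Along it,
\[
W(z)=\av{\vp(y(z,v))}-\vp(x(z)),\qquad y(z,v)=\exp_{x(z)}\big(e(x(z))P(z)v\big).
\]
Derivatives in $z$ are taken at $z=0$, and $\Delta_{z}=\de_{1}^{2}+\de_{2}^{2}$. Derivatives of $e$, $J$ and $\beta$ are taken at the origin. We write $w=Pv=y(0,v)$. By \eqref{coord},
\begin{equation}\label{center}
\tfrac12\Delta_{z}\vp(x(z))=\lambda-1 .
\end{equation}

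\smallskip
\noindent\emph{Step 1. Choice of $B_{1}$ and $\eta$.} Define
\[
B_{1}w=(D_{w}J)\xi+i(D_{\xi}e)w-(D_{i\xi}e)w,
\]
so that $|B_{1}|\leq C$. Write $\log Q=\log W(z)+\Psi(z)$, where
\[
\Psi=\log\theta(P(z))+\Gamma\big(\log r(P(z))^{2}\big)+h(\vp(x(z)))
\]
and $\Gamma(\sigma)=-\sigma+\log(1+(Ke^{\sigma})^{a/2})$. The function $\Gamma$ is convex, and $-1\leq\Gamma'\leq-\frac12$. We factor
\[
P(z)=(1+z\eta)(I+Z(z))P,\qquad Z(z)=(1+z\eta)^{-1}\big(z_{2}B_{1}+\tfrac12|z|^{2}B_{2}\big).
\]
Multiplication by a nonzero complex number is a similarity. Hence
\[
\log\theta(P(z))=\gamma_{1}(Z(z)),\qquad\log r(P(z))^{2}=\log|1+z\eta|^{2}+\gamma_{2}(Z(z)),
\]
where $\gamma_{1}(Z)=\log\theta((I+Z)P)$ and $\gamma_{2}(Z)=\log r((I+Z)P)^{2}$. Since $\theta\geq1/C$, the first and second derivatives of $\gamma_{1},\gamma_{2}$ at $Z=0$ are bounded by $C$.

The differential $dZ(0)=B_{1}dz_{2}$ involves neither $\eta$ nor $B_{2}$. The differential of $\log|1+z\eta|^{2}$ at $0$ is $2\operatorname{Re}(\eta\,dz)$, which can be any real covector. We may therefore choose $\eta$ so that
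\begin{equation}\label{eta}
d\Psi(0)=0,\qquad|\eta|\leq C(1+Ahp).
\end{equation}
Here and below $h=h(\vp(x_{0}))$. By \eqref{grad}, $r(1+|\eta|)\leq C't\leq1$.

\smallskip
\noindent\emph{Step 2. Choice of $B_{2}$.} Put $Y=\de_{1}y$. The formula for the exponential map gives
\begin{align*}
Y&=\xi+(D_{\xi}e)w+\eta w+O(r^{2}(1+|\eta|)),\\
\de_{2}y&=i\xi+(D_{i\xi}e)w+i\eta w+B_{1}w+O(r^{2}(1+|\eta|)).
\end{align*}
In particular $|Y-\xi|\leq C't$. Since $J(w)=i+D_{w}J+O(r^{2})$, our choice of $B_{1}$ yields
\begin{equation}\label{CR}
\de_{2}y=J(w)Y+O(r^{2}(1+|\eta|)).
\end{equation}
Similarly,
\begin{align*}
\tfrac12\Delta_{z}y&=\beta_{0}(\xi,\xi)+B_{2}w+E_{1}w+O(r^{2}(1+|\eta|^{2}+|B_{2}|)),\\
\beta_{w}(Y,Y)&=\beta_{0}(\xi,\xi)+E_{2}w+O(r^{2}(1+|\eta|^{2})),
\end{align*}
where
\begin{align*}
E_{1}w&=\tfrac12\big(\Delta_{z}e(x(z))\big)w+(D_{\xi}e)\eta w+(D_{i\xi}e)(i\eta w+B_{1}w),\\
E_{2}w&=(D_{w}\beta)(\xi,\xi)+2\beta_{0}\big(\xi,(D_{\xi}e)w+\eta w\big).
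\end{align*}
Set $B_{2}=E_{2}-E_{1}$. Then $|B_{2}|\leq C(1+|\eta|)$, and
\begin{equation}\label{drift}
\tfrac12\Delta_{z}y=\beta_{w}(Y,Y)+O(r^{2}(1+|\eta|^{2})).
\end{equation}

\smallskip
\noindent\emph{Step 3. The inequality.} By the chain rule,
\[
\Delta_{z}\vp(y)=D^{2}\vp(Y,Y)+D^{2}\vp(\de_{2}y,\de_{2}y)+D\vp\cdot\Delta_{z}y .
\]
Compare this with \eqref{coord}, using \eqref{CR}, \eqref{drift} and \eqref{local}. We obtain
\[
\tfrac12\Delta_{z}\vp(y)\geq\ti g_{w}(Y,Y)-|Y|_{w}^{2}-CW(1+|\eta|)-C'K^{-1/2}W(1+|\eta|^{2}).
\]
Terms linear in $w$ have average zero, so $\av{|Y|_{w}^{2}}=1+O(r^{2}(1+|\eta|^{2}))$. Also $r^{2}\leq C'W/K$. Averaging and subtracting \eqref{center}, we get
\begin{equation}\label{lapW}
\tfrac12\Delta_{z}W\geq\av{\ti g_{w}(Y,Y)}-\lambda-CW(1+|\eta|)-C'K^{-1/2}W(1+|\eta|^{2}).
\end{equation}

The second derivatives of $Z$ at $0$ are $O(1+|\eta|)$, the function $\log|1+z\eta|^{2}$ is harmonic, and $\Gamma$ is convex. With \eqref{center}, this gives
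\begin{equation}\label{lapPsi}
\tfrac12\Delta_{z}\Psi\geq-C(1+|\eta|)-Ah(\lambda-1)+\tfrac12A^{2}hp^{2}.
\end{equation}
The function $\log W+\Psi$ has a local maximum at $z=0$, and $d\Psi(0)=0$. Hence $dW(0)=0$ and $\Delta_{z}W+W\Delta_{z}\Psi\leq0$. By \eqref{lapW} and \eqref{lapPsi},
\[
\frac{\av{\ti g_{w}(Y,Y)}-\lambda}{W}\leq Ah\lambda-Ah-\tfrac12A^{2}hp^{2}+C(1+|\eta|)+C'K^{-1/2}(1+|\eta|^{2}).
\]
From \eqref{eta} and $1\leq h\leq C'$ we have, for $K$ large,
\[
C(1+|\eta|)\leq\tfrac14A^{2}hp^{2}+Ch,\qquad C'K^{-1/2}(1+|\eta|^{2})\leq\tfrac14A^{2}hp^{2}+1 .
\]
So the right side is at most $Ah\lambda+(C_{0}-A)h$, where $C_{0}$ does not depend on $A$. Taking $A=C_{0}+1$ proves the lemma.
\end{proof}

\subsection{Almost constancy of the Laplacian}

On $\overline{B}$ define
\[
U(v)=\frac{\vp(Pv)}{W},
\]
and let $\mathcal{L}$ be the second order operator with constant coefficient matrix $r^{2}(P^{*}P)^{-1}$. It satisfies the hypothesis of Lemma \ref{linear}. If $\Delta_{0}$ is the Euclidean Laplacian of our coordinates, then
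\begin{equation}\label{LU}
\mathcal{L}U(v)=\frac{r^{2}}{W}(\Delta_{0}\vp)(Pv).
\end{equation}
Also $|D^{2}U|\leq C$, by \eqref{local}.

\begin{lemma}\label{almost}
There is a constant $c_{2}$ such that $\|(\mathcal{L}U)^{\rm ev}-c_{2}\|_{L^{d}(B)}\leq C't^{2a}$.
\end{lemma}

\begin{proof}
Let $\xi_{1},\dots,\xi_{n}$ be a unitary basis diagonalizing $\ti g_{0}$, with eigenvalues $\lambda_{1},\dots,\lambda_{n}$. Let $Y_{1},\dots,Y_{n}$ be the corresponding vectors from Lemma \ref{mainineq}. Let $H(v)$ be the matrix of the Hermitian form $\ti g_{Pv}$ in the basis $Y_{l}/\sqrt{\lambda_{l}}$, and put $S=W\sum_{l}\lambda_{l}^{-1}$. Divide the inequality of Lemma \ref{mainineq} for $\xi_{l}$ by $\lambda_{l}$, and sum over $l$. As $W\leq Ct^{2}$, this gives
\begin{equation}\label{upper}
\av{\tr H}+S\leq n+C't^{2}.
\end{equation}
The Hermitian Gram matrix of $Y_{1},\dots,Y_{n}$ with respect to $g$ is within $C't$ of the identity. Therefore, with $c(v)=G(Pv)/G(0)$,
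\begin{align}
|(\det H)^{1/n}-c|&\leq C't\,c,\label{det}\\
\Big|\tr\ti g_{Pv}-\sum_{l}\lambda_{l}H_{ll}\Big|&\leq C't\,\tr\ti g_{Pv}\leq C'tK.\label{tr}
\end{align}

We have $G(0)^{-1}=(\prod_{l}\lambda_{l}^{-1})^{1/n}\leq\frac1n\sum_{l}\lambda_{l}^{-1}$, and $r^{2}\leq C'W/K$. So \eqref{H} implies
\begin{equation}\label{lower}
c^{\rm ev}\geq1-C'\Big(\frac{r^{2}}{G(0)}+r^{\alpha}\Big)\geq1-\frac{C'S}{K}-C't^{\alpha}.
\end{equation}
By \eqref{det} and the arithmetic-geometric mean inequality,
\begin{equation}\label{chain}
\av{\tr H}\geq n\av{(\det H)^{1/n}}\geq n(1-C't)\av{c^{\rm ev}} .
\end{equation}
Combining \eqref{upper}, \eqref{lower} and \eqref{chain} gives $S\leq C'S/K+C't^{\alpha}$. Hence $S\leq C't^{\alpha}$. The same three inequalities now give
\[
c^{\rm ev}\geq1-C't^{\alpha},\qquad\av{c^{\rm ev}}\leq1+C't,\qquad\av{\tr H-n(\det H)^{1/n}}\leq C't^{\alpha}.
\]
The first two show that $\av{|c^{\rm ev}-1|}\leq C't^{\alpha}$. The third, with Lemma \ref{AMGM}, the Cauchy-Schwarz inequality and \eqref{det}, shows that $\av{\|H-cI\|}\leq C't^{\alpha/2}$. Since $\sum_{l}\lambda_{l}\leq C'K$, we deduce from \eqref{tr} that
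\begin{equation}\label{trconst}
\av{\Big|(\tr\ti g_{Pv})^{\rm ev}-\sum_{l}\lambda_{l}\Big|}\leq C'Kt^{\alpha/2}.
\end{equation}

On $\{|y|\leq2r\}$ the coefficients in \eqref{coord} vary by $O(r)$. There $|D\vp|+|D^{2}\vp|\leq CK$, so $D\vp$ varies by $O(rK)$. Hence
\[
\tr\ti g_{Pv}=\tfrac12(\Delta_{0}\vp)(Pv)+\text{const}+O(rK).
\]
Together with \eqref{trconst}, \eqref{LU} and $r^{2}/W\leq C'/K$, this gives a constant $c_{2}$ with
\[
\av{|(\mathcal{L}U)^{\rm ev}-c_{2}|}\leq C't^{\alpha/2}.
\]
As $\mathcal{L}U$ is bounded, so is $c_{2}$. Interpolating between $L^{1}$ and $L^{\infty}$ bounds the $L^{d}$ norm by $C't^{\alpha/(2d)}=C't^{2a}$.
\end{proof}

\subsection{Proof of Proposition \ref{second}}

We use the maximality of $Q$ twice more.

First we compare with scale zero. For $w=Pv$, the map $P'=e(w)P$ into $T_{w}M$ has the same values of $r$ and $\theta$ as $P$. Since \eqref{zero} is at most $Q_{\max}$,
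\[
\frac{\tr\big(P'^{*}\,\nabla^{2}\vp(w)\,P'\big)}{(2d+4)W}\leq(1+t^{a})\,e^{h(\vp(0))-h(\vp(w))}\leq1+t^{a}+C't,
\]
where we used \eqref{grad} in the last step. At $w$ we have $e=I+O(r)$, and the Christoffel symbols are $O(r)$. So, by \eqref{local}, the left side equals $\frac{\Delta U(v)}{2d+4}+O(r)$. Hence there is a constant $C_{1}$, of type $C'$, such that
\[
u:=1+t^{a}+C_{1}t-\frac{\Delta U}{2d+4}\geq0\quad\text{on }B .
\]
By the definition of $W$ we have $\av{U}-U(0)=1$. So \eqref{mean} gives
\begin{equation}\label{mass}
\int_{B}uk=t^{a}+C_{1}t .
\end{equation}

Next we vary the size of the ellipsoid. Applying \eqref{mean} to $U(sv)$, for $s$ near $1$, we find
\[
\frac{Q(x_{0},sP)}{Q(x_{0},P)}=\frac{1+s^{a}t^{a}}{1+t^{a}}\Big(1+t^{a}+C_{1}t-\int_{B}u(sv)k(v)\,dv\Big).
\]
The derivative of this function vanishes at $s=1$. In view of \eqref{mass}, this means that
\begin{equation}\label{scale}
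\int_{B}(v\cdot\nabla u)k=\frac{a\,t^{a}}{1+t^{a}}\geq\frac a2\,t^{a}.
\end{equation}

We now apply Lemma \ref{linear}, recalling that $4d\mu=a/4$. By \eqref{mass}, \eqref{scale} and Lemma \ref{almost},
\[
\frac a2\,t^{a}\leq\frac a4\,(t^{a}+C_{1}t)+C't^{2a}.
\]
This is impossible, because $t>0$ and $t\to0$. Proposition \ref{second} is proved.\qed

\section{Proofs of Theorems \ref{Main}, \ref{Schauder}, \ref{Degenerate} and Corollary \ref{Green}}

\begin{proof}[Proof of Theorem \ref{Main}]
Proposition \ref{known} bounds $\sup_{M}|\vp|$. After enlarging $\Lambda$, Proposition \ref{second} bounds $\nabla^{2}\vp$. The gradient bound follows by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Degenerate}]
A semiconvex function on $M$ is Lipschitz. Mollify $F$ and $\psi$ in coordinate charts, patch with a partition of unity, and add $1/j$ to the approximation of $F$. This gives smooth functions $F_{j}>0$ and $\psi_{j}$, converging uniformly to $F$ and $\psi$, such that
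\[
\|F_{j}\|_{C^{1}}+\|\psi_{j}\|_{C^{\alpha}}\leq C,\qquad\nabla^{2}F_{j}\geq-Cg .
\]
In this proof $C$ denotes constants independent of $j$. Put $f_{j}=e^{\psi_{j}}F_{j}^{n}$ and $G_{j}=f_{j}^{1/n}$. For $|w|\leq1$ and $x_{\pm}=\exp_{x}(\pm w)$,
\begin{align*}
G_{j}(x_{+})+G_{j}(x_{-})&\geq e^{-C|w|^{\alpha}}e^{\psi_{j}(x)/n}\big(2F_{j}(x)-C|w|^{2}\big)\\
&\geq2G_{j}(x)-C\big(G_{j}(x)|w|^{\alpha}+|w|^{2}\big).
\end{align*}
So \eqref{H} holds uniformly in $j$.

Let $(\vp_{j},b_{j})$ be the smooth solution for $f_{j}$ given by Proposition \ref{known}. We bound $b_{j}$ as in \cite[Section 5]{Chu}. At a minimum point of $\vp_{j}$ we have $e^{b_{j}}f_{j}\geq1$, so $b_{j}\geq-C$. By \eqref{trace},
\[
ne^{b_{j}/n}G_{j}\leq n+\tfrac12\Delta\vp_{j}+d\vp_{j}(V).
\]
Integrate over $M$, integrate the last term by parts, and use the $L^{1}$ bound of Proposition \ref{known}. This gives $e^{b_{j}/n}\int_{M}G_{j}\,\omega^{n}\leq C$. Since $F\not\equiv0$, we conclude that $b_{j}\leq C$.

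Theorem \ref{Main}, applied to $e^{b_{j}}f_{j}$, now bounds $\vp_{j}$ in $C^{2}(M)$. On compact subsets of $\{F>0\}$ the functions $\log f_{j}$ are bounded in $C^{\alpha}$, so Proposition \ref{EK} bounds $\vp_{j}$ in $C^{2,\alpha}$ there. Along a subsequence, $b_{j}\to b$ and $\vp_{j}\to\vp$ in $C^{1}$, with $\vp\in C^{1,1}(M)\cap C^{2,\alpha}_{\rm loc}(\{f>0\})$.

It remains to pass to the limit in the equation. For a Hermitian matrix $H$ and a number $c\geq0$, the two conditions $H\geq0$ and $\det H=c$ together are equivalent to
\[
\min\big\{\tr(NH)-n(c\det N)^{1/n}\ :\ N\geq0,\ \tr N=1\big\}=0 .
\]
In this form our equation is continuous and degenerate elliptic. By the stability of viscosity solutions, $\vp$ is a viscosity solution with density $e^{b}f$. It therefore satisfies the equation wherever it is twice differentiable, which is almost everywhere.

Finally, let $N\geq n$ and let $s$ be a $C^{2}$ section. In a local unitary frame, $|s|^{N/n}$ is a convex function composed with a $C^{2}$ map, and so it is semiconvex.
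\end{proof}

\begin{proof}[Proof of Theorem \ref{Schauder}]
Run the preceding proof with $F_{j}=F=1$ and $\psi=\log f$. All its constants then depend only on $(M,\omega,J)$, $\alpha$ and $\|\log f\|_{C^{\alpha}}$. This gives a solution in $C^{2,\alpha}(M)$ with the stated bound.

Let $(\vp,b)$ and $(\vp',b')$ be two $C^{2}$ solutions. Comparing the equations at a maximum point and at a minimum point of $\vp-\vp'$ gives $b=b'$. Then $\vp-\vp'$ solves a linear elliptic equation with continuous coefficients and no zeroth order term. It is constant by the strong maximum principle, and the normalization makes it zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Green}]
We follow the reduction in \cite{PS,Chu}. Let $\pi:\hat M\to M$ be the blow-up at $p$, and let $s$ be a defining section of the exceptional divisor, in a line bundle with a smooth Hermitian metric. For small $\ve$, the form $\pi^{*}(\omega+\ve\ddbar(\chi\log|z|^{2}))$ extends across the divisor to a K\"ahler form $\hat\omega$. Moreover $\pi^{*}\omega^{n}=e^{\psi_{0}}|s|^{2n-2}\hat\omega^{n}$, with $\psi_{0}$ smooth.

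Since $2n-2\geq n$ and $\psi\circ\pi\in C^{\alpha}(\hat M)$, Theorem \ref{Degenerate} applies on $\hat M$. It gives $b\in\mathbb{R}$ and an $\hat\omega$-plurisubharmonic function $\hat\vp\in C^{1,1}(\hat M)$, of class $C^{2,\alpha}$ off the divisor, with
\[
(\hat\omega+\ddbar\hat\vp)^{n}=\pi^{*}(e^{\psi+b}\omega^{n}).
\]
Put $\vp=\ve\chi\log|z|^{2}+\hat\vp\circ\pi^{-1}$. This function solves the required equation on $M\setminus\{p\}$, and it extends to an $\omega$-plurisubharmonic function on $M$. Near $p$ it differs from $\ve\log|z|^{2}$ by a bounded function. By Demailly's comparison theorem \cite{Dem93}, its Monge-Amp\`ere mass at $p$ equals that of $\ve\log|z|^{2}$, which is $(2\pi\ve)^{n}$.
\end{proof}

\end{document}
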